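\documentclass{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pt}{\mathrm{pt}}
\title{Analytic Integrals and Subanalytic Sets in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Denef's conjecture on parametrized analytic integrals was proved by Cluckers over the $p$-adic fields. We show that it is false over every local field of positive characteristic. It fails for a polynomial in one variable and one parameter, even when all existentially definable functions are allowed in the answer. The proof rests on a finiteness theorem for the valuations of subanalytic functions, which needs no resolution of singularities and which also rules out cell decomposition. We further show that all infinite subanalytic sets with subanalytic complement are in subanalytic bijection with each other.
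\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a power of a prime $p$, let $K=\F_q((t))$ and $R=\F_q[[t]]$, and write $v$ for the $t$-adic valuation and $|x|=q^{-v(x)}$. A restricted power series $f$ over $K$ in variables $(\lambda,x)=(\lambda_1,\dots,\lambda_s,x_1,\dots,x_m)$ gives a parametrized integral
\begin{equation}\label{integral}
I(\lambda)=\int_{R^m}|f(\lambda,x)|\,|dx|,
\end{equation}
where $R^m$ has measure $1$. A \emph{subanalytic constructible function} is an element of the $\Q$-algebra generated by the functions $v(h)$ and $|h'|$, with $h,h'$ subanalytic and $h$ nowhere zero. We take ``subanalytic'' in the wide sense of ``existentially definable''; see Terminology and Notation below.

Over a finite extension of $\Q_p$, the function $I$ is constructible. Denef proved this for polynomials \cite{Denef3} and conjectured it for analytic $f$ \cite{Denef1}. Cluckers \cite{C} deduced the conjecture from an analytic cell decomposition theorem. This statement underlies the rationality of the Poincar\'e series of Igusa, Serre and Oesterl\'e \cite{Denef,DvdD}. For fixed $f$ with coefficients in $\Z$ or $\Z[[t]]$, the method extends to $\F_q((t))$ once $p$ is large in terms of $f$ \cite{Pas,CLR}. For a fixed field $\F_q((t))$, the theory has remained out of reach; see for instance \cite{CLNV}.

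One obstacle has been resolution of singularities, which would make the existential theory of $(K,t)$ decidable \cite{DS}. A proof of resolution for $p$ large in terms of the dimension is sketched in \cite{PS}, where an announcement for all $p$ is also reported. One may therefore hope to carry Denef's theory over to $K$. We show that this is impossible in its classical form.

\begin{theorem}\label{main}
Let $f(\lambda,x)=x^p-\lambda^{p-1}x-\lambda^{p-1}$, so that $s=m=1$.
\begin{itemize}
\item[(i)] There is no neighborhood of $0$ on which $I$ agrees almost everywhere with a subanalytic constructible function.
\item[(ii)] Put $J(\lambda)=\int_R|f(\lambda,x)|^{-1}|dx|$. There is no subanalytic constructible $g$ and constant $c>0$ such that $c^{-1}g\le J\le cg$ at almost all $\lambda$ near $0$ where $J$ is finite.
\end{itemize}
\end{theorem}

The failure is not explained by the imperfection of $K$. For example, $\int_R|x^p-\lambda|\,|dx|$ is governed by the elements $\lambda_i$ in $\lambda=\sum_{i<p}t^i\lambda_i^p$, and these are subanalytic functions of $\lambda$. Theorem~\ref{main} says that no supply of existentially definable functions is sufficient.

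Our second result is a general restriction on subanalytic functions (theorem~\ref{thm:val}). Roughly, if one decomposes $a$ into $p^e$-th powers for a large enough fixed $e$, and the components have generic valuations, then these valuations determine $v(h(a))$ up to a bounded number of possibilities. The integral in theorem~\ref{main} detects the Swan conductor of $y^p-y=1/\lambda$, which has no such property. It follows that $K$ has no cell decomposition in the sense of \cite{C}, and no subanalytic selection (corollary~\ref{cor:cell}). A similar argument shows that Denef's theorem is not uniform over the finite extensions of $\Q_p$ (theorem~\ref{thm:mixed}).

That additive polynomials obstruct the $p$-adic description of $K$ was discovered by Kuhlmann \cite{K}, who showed that the $p$-adic axioms become incomplete. The idea of adjoining $p^e$-th components to make a projection separable is standard in the model theory of imperfect fields, and was applied to existentially definable sets by Anscombe \cite{A}. We need an analytic version of it, which we combine with the dimension theory of rigid subanalytic sets \cite{L,M}.

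Over $\Q_p$, infinite subanalytic sets are classified up to subanalytic bijection by their dimension \cite{C}. In section~\ref{sec:class} we find that over $K$ even this invariant disappears.

\begin{theorem}\label{class}
Let $X\subset K^n$ be infinite, and suppose that $X$ and $K^n\setminus X$ are subanalytic. Then there is a subanalytic bijection $X\to K$.
\end{theorem}

This strengthens the vanishing of the Grothendieck ring \cite{CH,CG}, whose proof is our first step.

We do not settle the rationality of Serre's series over $K$, nor the decidability of $K$ (see \cite{AK}), and we do not treat functions whose definition needs alternating quantifiers. If $K$ is model complete in the language of rings with parameters, then every function definable in that language is subanalytic, and theorem~\ref{main} covers all of them.

\subsection*{Terminology and Notation}
We write $K\{x\}$ for the ring of restricted power series in $x=(x_1,\dots,x_N)$, and refer to \cite{BGR} for its basic properties. It is a regular Noetherian ring of dimension $N$. We put $\wp(y)=y^p-y$ and $P_n=\{y^n\mid y\in K^\times\}$.

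\begin{definition}\label{def:sub}
A subset of $K^n$ is \emph{subanalytic} if it is a finite union of images of sets
\begin{equation}\label{V}
V=\{x\in R^N\mid f_1(x)=\dots=f_k(x)=0,\ g(x)\ne0\}
\end{equation}
under maps $(u_1/g,\dots,u_n/g)$, where $f_i,u_i,g\in K\{x\}$. A function is subanalytic if its graph is.
\end{definition}

This class is closed under finite unions, intersections, products and projections. It contains the algebraic sets, balls and graphs of restricted analytic functions, as well as their complements. Hence it consists of the sets existentially definable with parameters in the analytic language of \cite{C}. In characteristic zero the same definition gives the usual subanalytic sets, by \cite{DvdD}. A subanalytic subset of $R^n$ is a finite union of coordinate projections of sets \eqref{V}: add variables $z_i$ and equations $z_ig=u_i$.

For $e\ge0$, each $a\in K$ can be written uniquely as
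\[
a=\sum_{0\le w<p^e}t^w a_w^{p^e},\qquad a_w\in K,
\]
and $a\in R$ if and only if all $a_w\in R$. We call the $a_w$ the \emph{components} of $a$ at level $e$. For $a\in K^s$, we write $[a]_e\in K^{sp^e}$ for the tuple of components of all coordinates. The map $a\mapsto[a]_e$ is subanalytic. It follows that $P_n$ and its complement are subanalytic for all $n$. So the quantifier-free definable sets used in \cite{C} are subanalytic and have subanalytic complement.

\section{Valuations of subanalytic functions}\label{sec:val}

\begin{theorem}\label{thm:val}
Let $h:A\subset K^s\to K$ be subanalytic. For every sufficiently large $e$ there are finitely many affine hyperplanes in $\Q^{sp^e+1}$ with the following property. If $a\in A$ and no entry of $([a]_e,h(a))$ is zero, then the vector of valuations of these entries lies on one of the hyperplanes.
\end{theorem}

\begin{remark}
No single $e$ works for all $h$, as one sees by taking for $h$ a component at level $e+1$.
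\end{remark}

Let $C$ be the completion of an algebraic closure of $K$, with valuation ring $C^\circ$. It has a countable dense subset, namely the algebraic closure of $\F_q(t)$. For an ideal $P\subset K\{x\}$ and $G\in K\{x\}$ put
\[
W(P,G)=\{z\in(C^\circ)^N\mid P(z)=0,\ G(z)\ne0\}.
\]
We call a coordinate projection of such a set a \emph{rigid image}.

We use the dimension theory of sets definable in $C$ and its value group in Lipshitz's analytic language \cite{L}. It was developed in every characteristic by Martin \cite{M}. Dimension does not increase under definable maps, and for an affinoid set it is the Krull dimension. A subset of $C^n$ has dimension $n$ exactly when it has nonempty interior. Definable subsets of powers of the value group are semilinear and have their usual dimension. We need the following consequences.

\begin{theorem}[\cite{L,M}]\label{thm:dim}
Let $S\subset(C^\circ)^n$ be a coordinate projection of $W(P,G)$.
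\begin{itemize}
\item[(i)] If $\dim K\{x\}/P<n$, then $S$ has empty interior.
\item[(ii)] Suppose that $S$ has empty interior, and let $\rho_1,\dots,\rho_n$ be rational functions on $C^n$. Then the vectors $(v(\rho_1(z)),\dots,v(\rho_n(z)))$, for those $z\in S$ where all $\rho_i$ are defined and nonzero, lie on finitely many affine hyperplanes of $\Q^n$.
\end{itemize}
\end{theorem}

The difficulty is that equations which define a function on $K$-points need not define a finite-valued correspondence on $C$-points. The next two lemmas overcome this.

Call a prime ideal $P\subset K\{x\}$ \emph{rational} if every element outside $P$ is nonzero at some zero of $P$ in $R^N$.

\begin{lemma}\label{lem:jac}
Let $P$ be a rational prime, let $d=\dim K\{x\}/P$, and let $F$ be the fraction field of $K\{x\}/P$.
\begin{itemize}
\item[(i)] The space $\Omega_{F/K}$ has dimension $d$ and is spanned by the $dx_i$.
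\item[(ii)] Suppose that $dx_1,\dots,dx_d$ is a basis. Then there is $G\notin P$ such that $x_1,\dots,x_d$ are local analytic coordinates on $W(P,G)$, and also on its set of $K$-points.
\item[(iii)] For $b\in K\{x\}$, each Taylor coefficient of $b$ in these coordinates at $z\in W(P,G)$ has the form $H(z)/G(z)^k$, with $H\in K\{x\}$ and $k$ independent of $z$.
\end{itemize}
\end{lemma}

\begin{proof}
By Noether normalization, $F$ is finite over the fraction field of $K\{y_1,\dots,y_d\}$, which has $p$-basis $t,y_1,\dots,y_d$. So $[F:F^p]=p^{d+1}$ and $\dim\Omega_{F/\F_p}=d+1$.

The element $t$ is not a $p$-th power in $F$. Indeed, suppose $tw^p-u^p\in P$ with $w\notin P$. Evaluating at a zero of $P$ in $R^N$ where $w\ne0$ would make $t$ a $p$-th power in $K$. Thus $dt\neq0$, and $\Omega_{F/K}=\Omega_{F/\F_p}/F\,dt$ has dimension $d$. Since $t,x_1,\dots,x_N$ is a $p$-basis of $K\{x\}$, this space is the quotient of $\bigoplus F\,dx_i$ by the differentials of the elements of $P$. This proves (i).

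In the situation of (ii), there are therefore $F_1,\dots,F_{N-d}\in P$ with
\[
\Delta=\det(\partial F_i/\partial x_{d+j})\notin P.
\]
The local ring $K\{x\}_P$ is regular of dimension $N-d$. The $F_i$ are independent modulo the square of its maximal ideal, so they generate that ideal. Choose a multiple $G\notin P$ of $\Delta$ with $GP\subset(F_1,\dots,F_{N-d})$. Where $G\ne0$, the zeros of $P$ are those of the $F_i$, and the implicit function theorem gives (ii).

Finally, the Taylor coefficients of the implicit functions are found recursively by inverting the Jacobian matrix. This gives (iii).
\end{proof}

We may replace $G$ by any multiple outside $P$.

\begin{lemma}\label{lem:thin}
Let $h:A\subset R^s\to R$ be subanalytic. For every sufficiently large $e$, the set $\{([a]_e,h(a))\mid a\in A\}$ is covered by finitely many rigid images with empty interior.
\end{lemma}

\begin{proof}
We may suppose that the graph of $h$ is the image of a set $V$ as in \eqref{V} under a coordinate projection $x\mapsto(a(x),b(x))$.

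Put $M_e=sp^e$. The components $T_1,\dots,T_{M_e}$ at level $e$ are expressed in the components $T'_{ji}$ at level $e+1$ by
\begin{equation}\label{refine}
T_j=\sum_{i=0}^{p-1}t^i(T'_{ji})^p.
\end{equation}
Over $C$, this map is open. Hence the preimage in the unit polydisc of a rigid image with empty interior is again one. So a cover at one level gives a cover at all higher levels.

Call $V'\subset V$ \emph{thin} if, for some $e$, the points $([a(x)]_e,b(x))$ with $x\in V'$ are covered by finitely many rigid images with empty interior. Thin sets are closed under subsets and finite unions. If $V$ is not thin, there is thus an ultrafilter $\cU$ on $V$ containing no thin set. We derive a contradiction.

Let $K^*$ be the ultrapower of $K$ along $\cU$. Evaluation at $(x,[a(x)]_e)$ gives a homomorphism $K\{x,T\}\to K^*$. Let $P_e$ be its kernel, $A_e$ its image, and $F_e$ the fraction field of $A_e$. As $P_e$ is finitely generated, $(x,[a(x)]_e)$ is a zero of $P_e$ for $\cU$-almost all $x$. So $P_e$ is a rational prime. Put
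\[
n_e=\dim A_e-M_e.
\]

\smallskip\noindent\emph{Claim.} We have $n_{e+1}\le n_e$. The inequality is strict if $dT_1,\dots,dT_{M_e}$ are linearly dependent in $\Omega_{F_e/K}$.

\smallskip
Let $Y$ be the tuple of the $T'_{ji}$ with $i\ge1$. By \eqref{refine}, $A_{e+1}$ is finite over the image of $A_e\{Y\}$. The ring $A_e\{Y\}$ is a domain of dimension $\dim A_e+(p-1)M_e$, and $M_{e+1}=pM_e$. This gives $n_{e+1}\le n_e$, with strict inequality if $A_e\{Y\}\to A_{e+1}$ is not injective.

Now suppose that the $dT_j$ are dependent. Then $\sum_j\mu_j\,dT_j=\mu_0\,dt$ in $\Omega_{F_e/\F_p}$, with all $\mu_j\in A_e$ and $\mu_j\ne0$ for some $j\ge1$. The derivation $d/dt$ of $K$ induces a derivation of $K^*$. Applying it to this relation and using \eqref{refine}, we find
\[
\sum_j\mu_j\sum_{i=1}^{p-1}i\,t^{i-1}(T'_{ji})^p-\mu_0=0\quad\text{in }A_{e+1}.
\]
The left side is a nonzero element of $A_e\{Y\}$. This proves the claim.

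\smallskip
If $n_e\le0$ for some $e$, then the projection of $W(P_e,1)$ to the coordinates $(T,b)$ has empty interior, by theorem~\ref{thm:dim}(i). Then $\cU$ contains a thin set, a contradiction.

Otherwise the sequence $n_e$ stabilizes, and we can fix $e$ such that the $dT_j$ are independent. Complete them to a basis of $\Omega_{F_e/K}$ by the differentials of a subtuple $x'$ of $x$. Take $G$ as in lemma~\ref{lem:jac}, divisible by the series $g$ of \eqref{V}, and put $W=W(P_e,G)$.

The ideal $P_e$ contains the equations of $V$, and the equations expressing $a$ in terms of $T$. So each $K$-point $(x,T)$ of $W$ satisfies $x\in V$ and $T=[a(x)]_e$. At such points $b=h(a)$ is determined by $T$. Consider the Taylor coefficient of $b$ belonging to a nonconstant monomial in the local coordinates $x'$. It vanishes at every $K$-point of $W$. Write it as $H/G^k$. Then $GH$ vanishes at all $R$-valued zeros of $P_e$, so $H\in P_e$ by rationality. Hence the coefficient vanishes on all of $W$.

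Thus $b$ is locally constant on each fiber of $T:W\to C^{M_e}$. Since $C$ is a separable metric space, $b$ takes only countably many values on each fiber. The projection of $W$ to the coordinates $(T,b)$ therefore has empty interior. But $(x,[a(x)]_e)\in W$ for $\cU$-almost all $x$, so again $\cU$ contains a thin set.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:val}]
Split the graph of $h$ according to which of its $s+1$ coordinates lie in $R$. On each piece, invert the other coordinates. This gives finitely many subanalytic functions to which lemma~\ref{lem:thin} applies, and we take any $e$ large enough for all of them.

Put $Q=p^e$. For $u\in K^\times$, the components of $u^{Q-1}$ are polynomials over $\F_p[t]$ in those of $u$. Since $1/u=u^{Q-1}/u^Q$, we have $(1/u)_w=(u^{Q-1})_w/u$. So the components of $1/u$ are rational functions of the components of $u$. The theorem now follows from theorem~\ref{thm:dim}(ii).
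\end{proof}

\section{Classification of Subanalytic Sets}\label{sec:class}

Write $X\cong Y$ if there is a subanalytic bijection $X\to Y$. This is an equivalence relation on subanalytic sets, compatible with products and disjoint unions. Call $X\subset K^n$ \emph{complemented} if $X$ and $K^n\setminus X$ are subanalytic. We write $\pt$ for a one-point set.

\begin{lemma}\label{lem:absorb}
If $X$ is complemented, then $K\cong K\sqcup X$. Moreover, $R\cong K$.
\end{lemma}

\begin{proof}
We start as in \cite{CH,CG}. Let $A=R\setminus\{0\}$ and $Y=A^2$. The map $(x,y)\mapsto(x,y/x)$ on $\{v(x)\le v(y)\}$ and the map $(x,y)\mapsto(y,x/(ty))$ on $\{v(x)>v(y)\}$ show that $Y\cong Y\sqcup Y$.

Let $Z_1=R\cap\bigcup_{i=0}^{q-2}t^iP_{q-1}$. This is the set of nonzero elements of $R$ with leading coefficient $1$. From $Z_1=tZ_1\sqcup(1+tR)$ we get $Z_1\cong Z_1\sqcup R$. Hence
\[
Z=Y\sqcup Z_1\sqcup(Z_1\times R)
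\]
is unchanged up to $\cong$ by adding a copy of $Y$, of $R$, or of $R^2$. Since $R^2\sqcup\pt\cong Y\sqcup R\sqcup R$, we obtain
\[
Z\sqcup\pt\cong Z\sqcup R^2\sqcup\pt\cong Z\sqcup Y\sqcup R\sqcup R\cong Z.
\]

Taking components gives $K\cong K^{p^e}$ for every $e$. The set $Z$ can be realized as a complemented subset of some $K^{p^e}$, so $K\cong K\sqcup\pt$.

For complemented $X$ it follows that $X\times K\cong(X\times K)\sqcup X$. As $X\times K$ can also be realized as a complemented subset of some $K^{p^e}$, we get $K\cong K\sqcup X$.

Finally, $K\cong R\sqcup A$, by $x\mapsto1/(tx)$ outside $R$. So $R\sqcup R\cong K\sqcup\pt$. Since $R$ is a disjoint union of $q\ge2$ copies of itself, the first assertion gives $R\cong K$.
\end{proof}

\begin{lemma}\label{lem:arc}
Every infinite subanalytic set $X\subset K^n$ contains a complemented set $X_0\cong R$.
\end{lemma}

\begin{proof}
We may suppose that $X=\varphi(V)$ with $\varphi=(u_1/g,\dots,u_n/g)$, as in definition~\ref{def:sub}. For an ideal $P\supset(f_1,\dots,f_k)$, let $V_P$ be its zero set in $V$. Choose $P$ maximal such that $\varphi(V_P)$ is infinite. By maximality, $P$ is prime and contains every series vanishing on $V_P$. So $P$ is rational.

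We may suppose that $u_1/g$ is not constant on $V_P$. Apply lemma~\ref{lem:jac}, with $G$ divisible by $g$, and take a $K$-point $z$ of $W(P,G)$. The domain $K\{x\}/P$ injects into its completed local ring at $z$. Hence $u_1/g$ is not constant near $z$. Restrict to a suitable line in the local coordinates and rescale. This gives $\gamma:R\to X$, defined by restricted power series, whose first coordinate $\gamma_1(u)=\sum c_ju^j$ is not constant.

Let $Q=p^e$ be the largest power of $p$ dividing all $j>0$ with $c_j\ne0$. The components of $\gamma_1(u)$ at level $e$ are the restricted power series
\[
G_w(u)=\sum_j(c_{Qj})_w\,u^j.
\]
By the choice of $Q$, some $G_w$ has nonzero derivative. It therefore maps some ball $B\subset R$ bijectively onto a ball $B'$. Then $\gamma$ is injective on $B$, and $X_0=\gamma(B)\cong R$.

A point $y\in K^n$ lies outside $X_0$ if and only if either $(y_1)_w\notin B'$, or there is $u\in B$ with $G_w(u)=(y_1)_w$ and $\gamma(u)\ne y$. So $X_0$ is complemented.
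\end{proof}

\begin{proof}[Proof of theorem \ref{class}]
Take $X_0$ as in lemma~\ref{lem:arc}. The set $X\setminus X_0$ is complemented, so lemma~\ref{lem:absorb} gives $X\cong K\sqcup(X\setminus X_0)\cong K$.
\end{proof}

\section{Parametrized Analytic Integrals}\label{sec:int}

For an integer $m>0$ prime to $p$, put
\[
S_m=\{\lambda\in K^\times\mid 1/\lambda\in t^{-m}+\wp(K)\}.
\]
For $\lambda\in S_m$, the extension $y^p-y=1/\lambda$ has Swan conductor $m$. Since $p\nmid m$, we have
\begin{equation}\label{max}
|\wp(y)\pm t^{-m}|=\max(|y|^p,q^m)\qquad\text{for all }y\in K.
\end{equation}
In particular $S_m\subset tR$.

Say that partial functions $h_1,\dots,h_r$ \emph{do not separate} a set of points if each $h_i$ is either undefined at all of these points, or defined at all of them with the same valuation in $\Z\cup\{\infty\}$.

\begin{theorem}\label{thm:swan}
Let $h_1,\dots,h_r$ be subanalytic functions from subsets of $K$ to $K$. Let $U$ be a neighborhood of $0$, let $E\subset K$ have measure zero, and let $k\ge1$. Then there are distinct $m_1,\dots,m_k$ and points $\lambda_j\in(S_{m_j}\cap U)\setminus E$, all of the same valuation, which are not separated by $h_1,\dots,h_r$.
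\end{theorem}

\begin{proof}
Apply theorem~\ref{thm:val} to the functions $a\mapsto h_i(1/a)$, with a common $e\ge1$. Put $Q=p^e$, and let $B-2$ be the total number of hyperplanes obtained. Call a hyperplane \emph{vertical} if its equation does not involve the last coordinate.

Choose positive integers $n_0,\dots,n_{Q-1}$ such that $n_0>Qn_w$ for all $w\ge1$, and such that
\[
\nu=(-pn_0,-n_1,\dots,-n_{Q-1})
\]
satisfies none of the equations of the vertical hyperplanes. This is possible with $n_0$ as large as we wish. Consider the elements $a$ for which $[a]_e$ has valuation vector $\nu$. For these there are at most $B$ possibilities for $v(h_i(1/a))$, counting ``$\infty$'' and ``undefined''.

Put $u_w=t^{w-Qn_w}$ for $1\le w<Q$. For $0<m<n_0$ prime to $p$, define
\[
a^{(m)}=\wp(t^{-Qn_0})+\sum_{w=1}^{Q-1}(u_w-u_w^Q)+t^{-Qm}.
\]
Since $u^Q-u\in\wp(K)$ for all $u\in K$, we have $a^{(m)}\in t^{-m}+\wp(K)$. The components of $a^{(m)}$ at level $e$ are
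\[
a^{(m)}_0=t^{-pn_0}-t^{-n_0}-\sum_{w=1}^{Q-1}u_w+t^{-m},\qquad a^{(m)}_w=t^{-n_w}\quad(w\ge1).
\]
Their valuation vector is $\nu$, whatever $m$ is.

Both properties persist if we add an element of $tR$ to $a^{(m)}$. Indeed $tR\subset\wp(K)$ by Hensel's lemma, and the components change by elements of $R$. So we can choose $\lambda^{(m)}\in S_m\setminus E$ such that $[1/\lambda^{(m)}]_e$ has valuation vector $\nu$. All these points have valuation $pQn_0$.

Take $n_0$ so large that they lie in $U$, and that there are at least $kB^r$ admissible values of $m$. The pigeonhole principle finishes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $\lambda\in S_m$, say $1/\lambda=t^{-m}+\wp(y_0)$. By \eqref{max}, $y_0\in\lambda^{-1}R$. Substitute $x=\lambda(y+y_0)$, so that $y$ runs over $\lambda^{-1}R$ and
\[
f(\lambda,x)=\lambda^p\bigl(\wp(y)-t^{-m}\bigr).
\]
Using \eqref{max} again, we obtain
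\begin{align}
I(\lambda)&=|\lambda|^{1+p}\int_{\lambda^{-1}R}\max(|y|^p,q^m)\,|dy|,\label{Iformula}\\
J(\lambda)&=|\lambda|^{1-p}\int_{\lambda^{-1}R}\max(|y|^p,q^m)^{-1}\,|dy|.\label{Jformula}
\end{align}

A constructible function $g$ is built from finitely many subanalytic functions $h_i$. It is constant on any set of points that they do not separate.

For fixed $v(\lambda)$, the right side of \eqref{Iformula} is strictly increasing in $m$. So theorem~\ref{thm:swan} with $k=2$ proves (i).

Splitting \eqref{Jformula} at $|y|=q^{\lfloor m/p\rfloor}$ gives
\[
q^{-1}q^{-m(1-1/p)}\le|\lambda|^{p-1}J(\lambda)\le3\,q^{-m(1-1/p)}.
\]
On the $k$ points given by theorem~\ref{thm:swan}, the function $g$ is constant, while the ratio of the largest to the smallest value of $J$ is at least $q^{(k-1)(1-1/p)}/(3q)$. This exceeds $c^2$ for large $k$, which proves (ii).
\end{proof}

\begin{corollary}\label{cor:cell}
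Let $f$ be as in theorem~\ref{main}.
\begin{itemize}
\item[(i)] There is no finite partition of $R^2$ into cells
\[
\{(\lambda,x)\mid\lambda\in D,\ |\alpha(\lambda)|\mathbin{\square_1}|x-\gamma(\lambda)|\mathbin{\square_2}|\beta(\lambda)|,\ x-\gamma(\lambda)\in\mu P_n\}
\]
on each of which $|f|=|\delta(\lambda)|\,|(x-\gamma(\lambda))^a\mu^{-a}|^{1/n}$. Here $D,\alpha,\beta,\gamma,\delta$ are subanalytic, each $\square_i$ is $<$ or no condition, and the other conventions are those of \cite{C}.
\item[(ii)] The subanalytic set
\[
\Sigma=\{(\lambda,y)\in K^\times\times K\mid v(1/\lambda-\wp(y))\text{ is negative and prime to }p\}
\]
has no subanalytic section over its first projection.
\item[(iii)] In the language of rings with parameters, $K$ cannot both be model complete and have definable Skolem functions.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Translate by $\gamma(\lambda)$ on each cell. Then $I(\lambda)$ depends only on which sets $D$ contain $\lambda$, and on the valuations of the functions $\alpha,\beta,\delta$, which we restrict to the corresponding $D$. This contradicts theorem~\ref{thm:swan} and \eqref{Iformula}.

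(ii) Given a section $\sigma$, put $h(\lambda)=1/\lambda-\wp(\sigma(\lambda))$. By \eqref{max}, $v(h)=-m$ on $S_m$. This contradicts theorem~\ref{thm:swan}.

(iii) The ring $R$ is definable in the field $K$, and so is $\Sigma$. The two properties together would give an existentially definable section, contradicting (ii).
\end{proof}

We end with a counterpart in characteristic zero, where arbitrary formulas can be allowed. There is a theory of integration uniform in all $p$-adic fields, which uses sums over residue rings as additional ingredients \cite{CHal}. The next theorem shows that valuations of definable functions alone are not enough, even for fixed $p$.

\begin{theorem}\label{thm:mixed}
Let $\varphi_i(\lambda,z,c)$, for $i=1,\dots,r$, be formulas in the language of rings. There is $e_0$ with the following property. Let $L$ be a finite extension of $\Q_p$ with valuation ring $\mathcal{O}$ and ramification index at least $e_0$. Let $c$ be a tuple in $L$ for which each $\varphi_i$ defines a partial function $z=h_i(\lambda)$. Then there are two points of $\mathcal{O}$, not separated by $h_1,\dots,h_r$, at which
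\[
\lambda\mapsto\int_{\mathcal{O}}|x^p-\lambda|\,|dx|
\]
takes different values.
\end{theorem}

\begin{proof}
In a henselian field of characteristic zero, an element definable over a tuple in the language of rings is algebraic over the field generated by that tuple \cite{JK}. By compactness, there is a finite set of polynomials $H\in\Z[\lambda,z,c]$, independent of $L$ and $c$, such that each value $h_i(\lambda)$ is a root of one of the nonzero polynomials $H(\lambda,\cdot,c)$.

Fix $L$ and $c$, and let $\pi$ be a uniformizer, with $v(\pi)=1$. The coefficients of the $H$ with respect to $z$ are polynomials in $\lambda$ over $L$. The nonzero ones have together at most $D$ roots in an algebraic closure, with $D$ independent of $L$ and $c$. Each root $\rho$ satisfies $v(\rho-\pi^{pj})>pD$ for at most one $j\in\{0,\dots,D\}$. So there is $y=\pi^j$ with $v(\rho-y^p)\le pD$ for all roots $\rho$.

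For $m>pD$, put $\lambda_m=y^p+\pi^m$. The valuations of all the coefficients at $\lambda_m$ are independent of $m$. By the Newton polygon, the number of possibilities for $v(h_i(\lambda_m))$ is bounded independently of $L$ and $c$.

If moreover $m<v(p)$ and $p\nmid m$, then
\[
|(y+u)^p-\lambda_m|=\max(|u|^p,|\pi|^m)\qquad\text{for all }u\in\mathcal{O}.
\]
So the integrals at these $\lambda_m$ are pairwise different. For $v(p)$ large, the pigeonhole principle gives the two points.
\end{proof}

\end{document}
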